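\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\im}{Im}

\title{\bf Infinitely many mobility edges for diluted random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
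We study the adjacency operator of the Poisson Galton Watson tree with mean
$c$, the local limit of the Erd\H{o}s-R\'enyi graph $G(n,c/n)$. For large $c$,
we show that absolutely continuous spectrum disappears across a continuous
critical curve $c=E+O(1)$, and that this curve oscillates at arbitrarily small
scales. It follows that, for uncountably many and arbitrarily large $c$, the
absolutely continuous spectrum has infinitely many bands in a bounded interval.
\end{abstract}

\section{Introduction}

The spectral measure of $G(n,c/n)$, rescaled by $c^{-1/2}$, converges to a law
$\mu^c$, which is the rescaled expected spectral measure of a Poisson Galton
Watson tree \cite{BL}. Enriquez and M\'enard \cite{EM} expanded its moments in
$1/c$. They found that, although its support is unbounded, $\mu^c$ behaves to
second order as if it had an edge at $2+1/c$. One would like to know whether the
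spectrum has an edge in an exact sense. The natural candidate is a
\emph{mobility edge}: an energy where the absolutely continuous spectrum of the
tree stops.

Bordenave, Sen and Vir\'ag \cite{BSV} showed that $\mu^c$ has a continuous part
when $c>1$. Bordiga, Cipolloni and Salvi \cite{BCS} recently proved that its
absolutely continuous part then has a positive density almost everywhere. For the
tree itself, Arras and Bordenave \cite{AB} found absolutely continuous spectrum
at energies of order $\sqrt c$ when $c$ is large, while Becker and Oltman
\cite{BO} excluded it for barely supercritical percolation on regular trees.
Mobility edges have been established for degrees of order $\log n$ \cite{ADK} and
for the Anderson model with a regular single-site density on trees of large
degree \cite{AL}. In both cases there are finitely many. Numerical work at
constant degree, such as \cite{Sl}, looks for a single positive edge.

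\bigskip

We prove that this picture fails for the Poisson tree. There is a transition, at
energy $E=c+O(1)$, far beyond the end $2\sqrt c$ of the semi-circle
(Theorem \ref{curve}). But the critical curve is not monotone (Theorem
\ref{osc}), and for suitable $c$ the absolutely continuous spectrum disappears
and comes back infinitely often (Theorem \ref{main}).

The mechanism is the following. A star with $\lambda^2$ leaves has eigenvalue
$\lambda$. At energy $\lambda+\delta$ it creates a potential of order $1/\delta$
at the vertex to which it is attached, and this vertex stops conducting. A second
subtree can cancel the potential and reopen the vertex, in a narrow window of
energies. Nesting this construction $L$ times gives a window of width
$\delta^{2L}$ at a cost $p^L$, where $p$ does not depend on $\delta$. For small
$\delta$ the window is much smaller than the cost, which should produce a steep
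bump in the critical curve. Most of the work consists in showing that the other
configurations cannot mask the bump.

\bigskip

Several ingredients come from earlier work. The linearised operator of Section
\ref{sec:lin} goes back to Abou-Chacra, Anderson and Thouless \cite{AAT}. For
regular potentials, the corresponding criterion, and the fact that extended
states reach energies close to the branching number, are due to Aizenman and
Warzel \cite{AW}; see also \cite{Ba}. Unitary actions of $SL_2(\RR)$ are applied
to singular disorder in \cite{SVW,BO}, and a smooth minorant of the law of the
resolvent is obtained, by another method, in \cite{BCS}. The role of finite
subgraphs was noticed in \cite{KE}, and irregular phase boundaries were observed
numerically for three-dimensional percolation in \cite{UV}. Comparing the cost of
a configuration with its width is the idea behind Halperin's argument for the
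Bernoulli chain \cite{ST}.

\section{Spectrum of the Poisson Galton Watson tree}

Let $A$ be the (unscaled) adjacency operator of a Galton Watson tree with root
$o$ and Poisson offspring of mean $c$. It is almost surely essentially
self-adjoint, and $\cY(z)=1/\langle\delta_o,(z-A)^{-1}\delta_o\rangle$ satisfies
\begin{equation}\label{rec}
\cY(z)=z-\sum_{u}\frac1{\cY_u(z)},\qquad \im z>0,
\end{equation}
where the sum is over the children of $o$ \cite{BLS}. For almost every $E$, the
limit $\cY(E+i0)$ is almost surely finite and non-zero. The absolutely continuous
part of the spectral measure at $o$ has density
$\im\cY(E+i0)/\pi|\cY(E+i0)|^2$.

Throughout, $\lambda$ is a sufficiently large integer, $C$ and $\kappa$ are
positive absolute constants that may change from line to line, and $C_\lambda$
may depend on $\lambda$. Our main result is the following.

\begin{theorem}\label{main}
There are uncountably many $c\in[\lambda-C,\lambda+C]$ for which one can find
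non-empty deterministic open intervals $I_1<I_1'<I_2<I_2'<\cdots$ in
$(\lambda,\lambda+1)$ such that, almost surely on the event that the tree is
infinite,
\[
I_j\subset\sigma_{\rm ac}(A)\quad\text{and}\quad
I_j'\cap\sigma_{\rm ac}(A)=\emptyset\qquad\text{for all }j .
\]
For every $n$, the conclusion for $j\le n$ holds for all means in a neighbourhood
of $c$.
\end{theorem}

By \cite{BCS}, the $I_j'$ are not spectral gaps: they carry singular spectrum. We
do not prove that it is pure point, and we make no claim about Lebesgue-typical
$c$. Theorem \ref{main} follows from the next two statements, in which $\cE$ is
the set of transcendental numbers in $(\lambda,\lambda+1)$.

\begin{theorem}\label{curve}
There is a continuous function $c_*$ on $\cE$, with $|c_*(E)-E|\le C$, such that
the following holds whenever $|c-\lambda|\le\sqrt\lambda$, for almost every
$E\in\cE$. If $c<c_*(E)$, then $\cY(E+i0)$ is almost surely real. If $c>c_*(E)$,
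then $\im\cY(E+i0)>0$ almost surely on the event that the tree is infinite.
\end{theorem}

\begin{theorem}\label{osc}
There is a non-empty set $\cA\subset\cE$ such that every open interval meeting
$\cA$ contains points $E_-<E_*<E_+$ of $\cA$ with
$c_*(E_*)<\min(c_*(E_-),c_*(E_+))$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{curve}, an open interval on which $c>c_*$ lies in
$\sigma_{\rm ac}(A)$. On an open interval where $c<c_*$, all the $\cY_v$ have
real boundary values almost everywhere. So does each diagonal entry of the
resolvent, being a finite continued fraction in the $\cY_v$, and there is no
absolutely continuous spectrum.

Put $J_0=(\lambda,\lambda+1)$. Given $J_n$, choose in it disjoint open intervals
$U_-<U_*<U_+$ around the three points of Theorem \ref{osc}, so small that
$\sup_{U_*}c_*<\inf_{U_-\cup U_+}c_*$. Let $J_{n+1}$ be $U_*$ or $U_+$, making
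each choice infinitely often, and let $c$ belong to the closures of all the sets
$c_*(J_n\cap\cE)$. Different sequences of choices give different $c$. If
$J_{n+1}=U_*$ then $c<\inf_{U_-}c_*$, and if $J_{n+1}=U_+$ then
$c>\sup_{U_*}c_*$. In both cases the interval obtained lies to the left of
$J_{n+1}$. Finitely many of these strict inequalities survive a small change of
$c$.
\end{proof}

We use the following conventions. We always assume $|c-\lambda|\le\sqrt\lambda$,
and put
\[
k=\lambda^2,\qquad \eps=\lambda^{-k},
\]
so that $e^{Ck}\eps^\kappa$ is small. Up to Section \ref{sec:clusters}, $o(1)$
refers to $\lambda\to\infty$. The norm of a measure is its total variation, and a
measure is $L$-Lipschitz if it has an $L$-Lipschitz density on $\RR$. The circle
$\RR\cup\{\infty\}$ carries the distance $d$ given by $\arctan$ modulo $\pi$. The
map $y\mapsto-1/y$ is an isometry, and translation by $V$ is
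$2(1+V^2)$-Lipschitz.

We use Mecke's formula without comment. Summing over the vertices of generation
$n$ produces a factor $c^n$, and the other children of the $n$ ancestors form
independent Poisson families. Along the path, the recursion reads
\begin{equation}\label{chain}
Y_j=V_j-1/Y_{j-1},
\end{equation}
and we call the independent variables $V_j$ the \emph{side potentials}.

\section{The recursion at a real energy}

For a law $\rho$ on $\RR\setminus\{0\}$, let $F(\rho)=F_{c,E}(\rho)$ be the law
of $E-\sum_{i\le N}1/Y_i$, where $N$ is Poisson$(c)$ and the $Y_i$ are
independent with law $\rho$. Let $P_\rho$ be the Markov operator, acting on
measures on the circle, of \eqref{chain} with $V_j\sim\rho$. Differentiating
along a segment gives
\begin{equation}\label{diff}
F(\rho)-F(\rho')=cP_{\bar\rho}(\rho-\rho'),\qquad
\bar\rho=\int_0^1F(s\rho+(1-s)\rho')\,ds .
\end{equation}

\begin{lemma}\label{mix}
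Suppose that the law of each $V_j$ is within $c^{-400}$ of a $c^{20}$-Lipschitz
law on $[c/2,2c]$. Then $\PP(|Y_{200}|\le1)\le c^{-300}$ for every $Y_0$, and the
laws of $Y_{200}$ for two values of $Y_0$ are within $c^{-300}$ of each other.
\end{lemma}

\begin{proof}
We may replace the laws by the Lipschitz ones. Given $V_2,\dots,V_{199}$, we have
$Y_{199}=M(Y_1)$ for a M\"obius map with $M(\infty)\ge c/3$ and
$|M(y)-M(\infty)|\le(c/3)^{-394}/|y-y_0|$ for some $y_0$. As $Y_1$ is infinite or
has density at most $c^{11}$,
\[
\EE\min\big(1,c^{23}|Y_{199}-M(\infty)|\big)\le c^{-340}.
\]
Both claims follow by integrating over $V_{200}$.
\end{proof}

In particular, $n$ steps of such a chain multiply the norm of a measure of mass
zero by at most $c^{300-3n/2}$.

Write ${\rm Cau}(\zeta)$ for the Cauchy law with centre ${\rm Re}\,\zeta$ and
scale $\im\zeta\ge0$. Sums of independent Cauchy variables, and their images
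under real rational maps preserving the upper half-plane, are again Cauchy, and
the parameters transform by the same formulas.

\begin{proposition}\label{fix}
For $E\in\cE$, the map $F$ has a fixed point $\rho=\rho_{c,E}$ with the following
properties.
\begin{enumerate}
\item[(i)] $\rho$ dominates a $c^{19}$-Lipschitz measure $\rho^s$ on $[E-401,E]$
of mass at least $1-e^{-\kappa c}$.
\item[(ii)] $\rho([c/200,2c])\ge1-\eps^{0.98}$, and intervals of length $1/c$
have mass $o(1)$.
\item[(iii)] $\rho\ge\eps^{1.01}\,dy$ on $[-2,2]$.
\item[(iv)] If $\|\rho'-\rho\|\le c^{-1000}$, then
$\rho'-\rho=\sum_{n\ge0}(cP_{\bar\rho})^n(\rho'-F(\rho'))$, and so
$\|\rho'-\rho\|\le c^C\|\rho'-F(\rho')\|$. Moreover
$\|\rho_{c',E'}-\rho\|\le e^{-\kappa c}$ if $|c-c'|+|E-E'|\le e^{-c}$.
\item[(v)] For almost every $E$, $\rho=\EE\,{\rm Cau}(\cY(E+i0))$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Truncation.} The recursion $g=1/\max(E-\sum g_i,\,c/200)$ contracts the
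Wasserstein distance $W_1$ by a factor $C/c$. Let $\nu^\circ$ be its fixed point,
a law on $[1/E,200/c]$, and let $\rho^\circ$ be the law of $1/g$. A vertex with at
most $2c$ children has $g\le1/(E-400)$, so
$\int\lambda^{Eg}d\nu^\circ\le3\lambda$. Hence
$\PP(\sum g_i>E-c/200)\le e^{3\lambda c}\lambda^{-0.994k}$, and
\begin{equation}\label{approx}
\|F(\rho^\circ)-\rho^\circ\|\le\eps^{0.99}.
\end{equation}

\emph{Shifts.} Let $0\le j\le15$ and $1\le m\le c^{j/2+0.4}$. Attach $m$ new
subtrees to independent uniform vertices of generation $j$. The next generation
is Poisson with mean about $c^{j+1}$, so the law of the tree changes by $o(1)$.
With probability $1-o(1)$, all values in generations $0,\dots,j+1$ are
$(1+o(1))/c$, before and after the change. Iterating
$g'-g=gg'(\sum g_i'-\sum g_i)$, we obtain $g\sim\nu^\circ$ and $g'$, with law
within $o(1)$ of $\nu^\circ$, such that
\begin{equation}\label{shift}
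g'-g=(1+o(1))\,mc^{-2j-3}\quad\text{with probability }1-o(1).
\end{equation}
For $c^9<|\xi|\le c^{31}$ we can choose $j\ge4$ and $m\le c^2$ with
$mc^{-2j-3}|\xi|\in[\frac12,1]$. Thus $\widehat{\nu^\circ}(\xi)=o(1)$ in this
range.

\emph{Smoothness.} Let $\nu_0$ be the convolution of $\nu^\circ$ with the uniform
law on $[0,c^{-30}]$, and let $\nu_n$ be its iterates under the truncated
recursion. Then $W_1(\nu_n,\nu^\circ)\le c^{-30}$. We claim that $\nu_n$
dominates a measure $\sigma_n$ of mass at least $0.9$ with
$|\hat\sigma_n(\xi)|\le\min(\frac12,c^{31}/|\xi|)$ for $|\xi|>c^9$. This holds
for $n=0$. Assume it for $n$, and restrict the law of $E-\sum g_i$ to the event
that there are at most $2c$ terms, at least $c/2$ of which come from $\sigma_n$.
The result has mass at least $1-e^{-\kappa c}$, lives on $[E-401,E]$, and is
$c^{19}$-Lipschitz by Fourier inversion. Its image $\sigma_{n+1}$ under
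$y\mapsto1/y$ is $c^{24}$-Lipschitz. This gives the claim for $|\xi|\ge c^{25}$,
and for smaller $\xi$ we have $\hat\sigma_{n+1}=\widehat{\nu^\circ}+o(1)$. By
compactness $\nu^\circ$ dominates such a Lipschitz measure too. The construction
applied to it gives a $c^{19}$-Lipschitz measure $\rho^{\circ s}\le\rho^\circ$.

\emph{Fixed point.} By \eqref{diff}, \eqref{approx} and Lemma \ref{mix},
$F^{200}$ contracts the ball of radius $c^{-1000}$ around $\rho^\circ$ into
itself, by a factor $c^{-100}$. Start from a law with a density. The iterates can
only have atoms at the values $\cY(E)$ of finite trees, which are non-zero
because $E$ is transcendental. They converge to a fixed point $\rho$, unique in
the ball, with $\|\rho-\rho^\circ\|\le\eps^{0.98}$. This gives (ii), since
$\sum g_i=N/E+O(1/c)$ with probability $1-o(1)$.

The law of $1/Y$ under $\rho$ dominates $\chi\nu^\circ$, where $0\le\chi\le1$ and
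$\int(1-\chi)d\nu^\circ\le\eps^{0.98}$. Each convolution defining
$\rho^{\circ s}$ has at least two factors with bounded density, so inserting
$\chi$ in all factors changes the density by at most $c^C\eps^{0.98}$. Hence (i)
holds with $\rho^s=(\rho^{\circ s}-e^{-c})_+$. The first part of (iv) follows
from \eqref{diff} and Lemma \ref{mix}. For the second, the two laws $\rho^\circ$
are within $c^Ce^{-c}$ for $W_1$, and each is within $e^{-\kappa c}$ of a
$c^{19}$-Lipschitz measure.

\emph{Proof of (iii).} Let $\nu^s$ be the image of $\rho^s$ under $y\mapsto1/y$.
It is $c^{24}$-Lipschitz and lives on an interval of length $C/c^2$, so the set
$\Omega$ where its density exceeds $2$ has $\nu^\circ$-mass $1-o(1)$. Apply
\eqref{shift} with $j\le11$ and $m\in\{1,\lfloor c^{0.4}\rfloor\}$. We get $24$
pairs of points of $\Omega$, whose differences range from about $c^{-25}$ to
about $c^{-2.6}$, with successive ratios at most $2c^{1.6}$. Take
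$n=\lceil c^{1.7}\rceil$ terms from each pair. The possible sums are
$2c^{-25}$-dense in an interval of length $c^{-0.9}/2$. The density of $\nu^s$ is
at least $1$ within $c^{-24}$ of $\Omega$, so $(\nu^s)^{*24n}$ has density at
least $c^{-Cn}$ on that interval. A sum of $N\le2k$ further terms has standard
deviation $O(1/c)$, and its mean increases with $N$ by steps of about $1/c$. For
each $y\in[-2,2]$, some $N=(1+o(1))k$ therefore gives density at least $c^{-Cn}$
at $E-y$. The probability of having $N+24n$ children is $\eps^{1+o(1)}$.

\emph{Proof of (v).} For small $\eta>0$, the map
$\rho'\mapsto F(\rho')*{\rm Cau}(i\eta)$ has the same contraction property on
the same ball. Its $n$-th iterate is $\EE\,{\rm Cau}(\cY^{(n)}(E+i\eta))$, where
$\cY^{(n)}$ solves \eqref{rec} with real boundary values at generation $n$. We
have $1/\cY^{(n)}(z)\to1/\cY(z)$ in $L^1$, by contraction if $(\im z)^2>c$ and
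then everywhere by Vitali's theorem. So $\EE\,{\rm Cau}(\cY(E+i\eta))$ lies in
the ball. For almost every $E$, its weak limit as $\eta\to0$ is a fixed point of
$F$ in the ball.
\end{proof}

\section{Linearisation}\label{sec:lin}

\subsection{The transfer operator}

Let $\pi$ be the unitary action of $SL_2(\RR)$ on $L^2(\RR)$ by M\"obius changes
of variable. The step \eqref{chain} corresponds to
$M_V=\left(\begin{smallmatrix}V&-1\\1&0\end{smallmatrix}\right)$, and
\[
\pi(M_V)f(y)=Uf(V-y),\qquad Uf(x)=|x|^{-1}f(1/x).
\]
The operator $U$ is a unitary involution. If $e_\zeta$ is the square root of the
density of ${\rm Cau}(\zeta)$, then $\pi(M)e_\zeta=e_{M\zeta}$. The function
$\Xi(M)=\langle\pi(M)e_i,e_i\rangle$ is the mean of $1/\|Mv\|$ over unit vectors
$v$, whence
\begin{equation}\label{xi}
\|M\|^{-1}\le\Xi(M)\le C\|M\|^{-1}\log(2\|M\|).
\end{equation}

Call a sub-probability measure $\rho$ \emph{regular} if it is within $\eps^2$ of
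some $\rho_{c,E}$. Let $r(\rho)$ be the spectral radius of
$T_\rho=\int\pi(M_V)\rho(dV)$, and put
\[
\Lambda(c,E)=c\,r(\rho_{c,E}).
\]
The critical curve will be $\{\Lambda=1\}$.

By \eqref{xi}, $r=r(\rho)\ge1/(2c)$. Write $T_\rho^2=T_{\rho^s}^2+Q$, so that
$\|Q\|\le e^{-\kappa c}$. The operator $T_{\rho^s}$ maps $L^2$ to bounded
Lipschitz functions. Consequently, if $\|h\|_2\le1$ and $f=T_{\rho^s}^2h$, then
$f/e_i$ has Lipschitz norm at most $c^C$ on the whole circle. In particular
$T_{\rho^s}^2$ is compact. A positive operator whose essential spectral radius is
smaller than its spectral radius $r$ has a non-negative eigenfunction for $r$
\cite{Nu}. Let $h$ be one, with $\|h\|_2=1$. Then
\begin{equation}\label{exp}
h=\sum_{j\ge0}r^{-2j-2}Q^jf=\int\theta(w)\,\pi(M_w)f\;\QQ(dw),\qquad|\theta|\le1 .
\end{equation}
Here $w=(V_1,\dots,V_n)$ runs over words of even length and
$M_w=M_{V_n}\cdots M_{V_1}$. On words of length $n$, with
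$\rho^b=|\rho-\rho^s|$,
\[
\QQ=(2c)^{n+2}\big((\rho^s+\rho^b)^{\otimes2}-(\rho^s)^{\otimes2}\big)^{\otimes n/2},
\]
which has mass at most $c^Ce^{-\kappa cn}$. Any $\rho^s$ from Proposition
\ref{fix} with $\|\rho-\rho^s\|\le e^{-\kappa c}$ may be used. We may also use in
\eqref{exp} the measure $\QQ$ of $\rho_{c,E}$ instead of that of $\rho$, with an
error $c^C\|\rho-\rho_{c,E}\|$ in $L^2$.

\begin{lemma}\label{kernel}
Let $\rho,\rho'$ be regular, with eigenfunctions $h,h'$, and put $a=Uh$,
$a'=Uh'$. Then $r(\rho)=(1+O(1/c))/E$, $\langle a,h'\rangle\ge\eps^{0.53}$, and
\begin{equation}\label{bil}
r(\rho)-r(\rho')=\int\phi\,d(\rho-\rho'),\qquad
\phi=\frac{a*a'}{\langle a,h'\rangle}.
\end{equation}
Moreover $\phi$ is uniformly within $\eps^{0.4}$ of a function
$\phi_0\ge\kappa/(|y|+1/c)$ which, on $|y|\ge3$, is a $C$-Lipschitz function of
$1/y$ vanishing at $y=\infty$.
\end{lemma}

\begin{proof}
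Let $Sf(y)=\int f(V-y)\rho(dV)$. This is a self-adjoint contraction and
$Sa=rUa$, which gives \eqref{bil}. Split $a=a_1+a_2$, where $a_1$ is the
restriction to $I=[-1,1]$. As $U$ exchanges $I$ and its complement, pairing
$Sa=rUa$ with $a_1$ and with $a_2$ gives
\begin{equation}\label{balance}
\langle a_1,Sa_1\rangle=\langle a_2,Sa_2\rangle .
\end{equation}
By Proposition \ref{fix}(iii),
$\|a_2\|_2^2\ge\eps^{1.01}\|a_1\|_1^2-\eps^2$. Also
$r=\|Sa\|_2\le c^C\|a_1\|_1+e^{-\kappa c}+\|a_2\|_2$. Hence
$\|a_2\|_2\ge\eps^{0.51}$.

On $I$ we have $rh=Kh+O(\eps^{0.98})$ in $L^2$, where
\[
Kf(y)=\int_{[c/200,2c]}\frac1{V-y}\,f\Big(\frac1{V-y}\Big)\rho(dV).
\]
Let $K_s$ be the same operator for $\rho^s$. It maps $L^2(I)$ to ${\rm Lip}(I)$
with norm at most $c^C$, and $K-K_s$ has norm at most $e^{-\kappa c}$ on both
spaces. So $h_0=(r-K+K_s)^{-1}K_sh$ is Lipschitz,
$\|h-h_0\|_{L^2(I)}\le\eps^{0.97}$, and $rh_0-Kh_0=K_s(h-h_0)$ has Lipschitz norm
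at most $\eps^{0.96}$. Put $b=\|h_0\|_\infty$, which is at least $\eps^{0.52}$.
Since $|(Kf)'|\le Cc^{-2}\|f\|_\infty+Cc^{-3}\|f'\|_\infty$, the function $h_0$
is $Cb/c$-Lipschitz. Thus $h_0=b(1+O(1/c))$, which gives the value of $r$. Now
\eqref{balance} yields $\kappa b^2/c\le\rho([-2,2])$, so $b\le\eps^{0.48}$ and
$\|a_1\|_1\ge c^{-C}$. With the same notation for $a'$,
\[
\langle a,h'\rangle=(1+o(1))\big(b'\|a_1\|_1+b\|a_1'\|_1\big)\ge\eps^{0.53}.
\]

For $|y|\ge3$ we have $a_1*a_1'(y)=0$, $a_2*a_2'\le Cbb'$, and
\[
a_1'*a_2(y)=\int_I\frac{a_1'(x)}{|y-x|}\,h_0\Big(\frac1{y-x}\Big)dx+O(\eps^{0.97}).
\]
Together with the symmetric term, this defines $\phi_0$ on $|y|\ge3$.

It remains to bound $\phi$ from below. The next inequalities hold up to errors
$\eps^{0.96}$ in $L^2$. Inserting $a_2(x)\ge b/(2|x|)$ in $ra=USa$, with
$V\in[E-401,E]$, gives $a(x)\ge\kappa b/(|x|+1/c)$ outside an interval of length
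$C/c^2$. Inserting this bound again and using Proposition \ref{fix}(ii) removes
the exception. The equation $rh=Sa$ also shows that $h$ has $L^2$ norm at most
$c^Cb$ on $|y|\le c/400$. So most of the mass of $a_1$, and likewise of $a_1'$,
lies in $|x|\le400/c$. Bounding $a*a'$ below by $a*a_1'$ and by $a_1*a'$ ends the
proof.
\end{proof}

By \eqref{exp}, $a*a'$ is a superposition, over pairs of words $w,w'$, of the
functions $\Theta=(U\pi(M_w)f)*(U\pi(M_{w'})f')$. Put
$\zeta=1/\overline{M_wi}$, so that
$(1+|\zeta|^2)/\im\zeta\asymp\|M_w\|^2$, and define $\zeta'$ similarly. Every
M\"obius map is an isometry of the circle followed by an affine map. Hence
$U\pi(M_w)f$ is bounded by $c^Ce_\zeta$, and its derivative has $L^2$ norm at
most $c^C/\im\zeta$. With \eqref{xi}, this gives
\begin{equation}\label{theta}
\Big|\frac{d\Theta}{dV}\Big|\le\frac{c^C}{\max(\im\zeta,\im\zeta')},\qquad
|\Theta(V)|\le\frac{c^C}{\|M_{wV\bar w'}\|^{1/2}},\qquad
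\|M_{wV\bar w'}\|^2\asymp\frac{|V-\zeta-\zeta'|^2}{\im\zeta\,\im\zeta'},
\end{equation}
where $wV\bar w'$ is the word $w$ followed by $V$ and by $w'$ reversed. Writing
$d=d(V,V')$, we deduce
\begin{equation}\label{holder}
|\Theta(V)-\Theta(V')|\le c^C\min(1,\mathcal Kd)^{1/8},\qquad
\mathcal K=\frac{(1+|\zeta|+|\zeta'|)^2}{\max(\im\zeta,\im\zeta')}.
\end{equation}
Indeed, for small $\mathcal Kd$, use the second bound of \eqref{theta} if $|V|$
and $|V'|$ both exceed $(1+|\zeta|+|\zeta'|)(\mathcal Kd)^{-1/4}$, and the first
one otherwise.

\subsection{The influence of one vertex}

Let $\phi$ be as above, with $\phi(\infty)=0$. Let $Y_n^y$ be the chain
\eqref{chain} started from $y$, whose side potentials have a regular law
$\bar\rho$. Put
\[
\psi(y)=\sum_{n\ge0}c^n\,\EE\big[\phi(Y_n^y)-\phi(Y_n^\infty)\big].
\]
By Lemma \ref{mix}, $\|\psi\|_\infty\le c^C\|\phi\|_\infty\le\eps^{-0.54}$. If
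$\rho=\rho_{c,E}$ and $\rho'$ is a law within $\eps^3$ of $\rho$, then
\eqref{bil} and Proposition \ref{fix}(iv) give
\begin{equation}\label{resp}
r(\rho')-r(\rho)=\int\psi\;d\big(\rho'-F(\rho')\big).
\end{equation}
Part (a) of the next lemma says that, up to a tiny error, a vertex conducts least
when it is blocked, that is when $y=\infty$.

\begin{lemma}\label{infl}
(a) $\psi(y)\ge\kappa\one_{|y|\le1}-\eps^{1/3}$.

(b) $|\psi(y)-\psi(y')|\le C|1/y-1/y'|+\eps^{1/3}$ if $|y|,|y'|\in[3,\infty]$.

(c) $|\psi(y)-\psi(y')|\le\eps^{1/3}$ if $d(y,y')\le1/C_\lambda$.
\end{lemma}

\begin{proof}
Conditioning $\bar\rho$ on $[c/200,2c]$ changes $\psi$ by at most
$c^C\eps^{0.98}\|\phi\|_\infty$, as one sees by telescoping the powers of the two
Markov operators and applying Lemma \ref{mix} on both sides. Changing $\phi$ by
$\eps^{0.4}$ changes $\psi$ by at most $c^C\eps^{0.4}$. We make the first change,
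and for (a) and (b) we replace $\phi$ by $\phi_0$.

If $|y|,|y'|\ge3$, then $|1/Y_n^y-1/Y_n^{y'}|\le(C/c^2)^n|1/y-1/y'|$, which gives
(b).

We prove (a) path by path. For $n\ge1$ we have $Y_n^\infty\ge c/300$, so
$\phi_0(Y_n^\infty)\le C/c$. Call $j$ small if $j=0$ or $|Y_j^y|<\kappa_1c$,
where $\kappa_1$ is a small constant, and put $z_j=c^j\min(c,1/|Y_j^y|)$. The
term of a small index $j$ is at least $\frac12c^j\phi_0(Y_j^y)\ge\kappa z_j$. If
$j$ is small and $j+1,\dots,j+i$ are not, then
\[
|1/Y_{j+i}^y-1/Y_{j+i}^\infty|\le(C/c^2)^i\min(c,1/|Y_j^y|).
\]
So the terms between $j$ and the next small index have absolute sum at most
$Cz_j/c$. Every partial sum is therefore at least $\kappa z_0/2$.

For (c), keep in \eqref{exp} only the words of length at most $c^2$ with letters
in $[-2c,2c]$. This changes $\phi$ by less than $\eps^{0.4}$. By \eqref{holder},
every term of the series then has a modulus of continuity depending only on
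$\lambda$ and $n$, and the series converges geometrically.
\end{proof}

\section{Finite clusters and the critical curve}\label{sec:clusters}

\subsection{Ports and clusters}

Fix $E_*\in\cE$ and let $\nu$ be the law of $g=1/Y$ under $\rho_{c,E_*}$. We cut
the tree at vertices where the law of $Y$ is smooth enough to absorb a small
change of energy. Recall the minorant $\nu^s\le\nu$, the image of $\rho^s$, and
let $\sigma$ have density $(\nu^s-1)_+$. Its mass is $1-o(1)$.

\begin{definition}
Each vertex carries a value $Y_v=1/g_v=E_*-\sum_ug_u$, the sum being over its
children. It is \emph{eligible} if it has at most $c^2$ children, all with
$|g_u|\le1$, and one of them is marked. It is a \emph{port} if it is eligible and
an independent coin, of success probability $1-c^{-2000}$, succeeds. Otherwise it
is \emph{free}. A port is \emph{marked} with probability
$(d\sigma/d\nu^p)(g_v)$, where $\nu^p$ is the law of $g_v$ restricted to the
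event that $v$ is a port. Free vertices are not marked.
\end{definition}

This is consistent. If the children have law $\nu$, with marked part $\sigma$,
then $\nu^p\le\nu$ is determined and has mass at least $1-2c^{-2000}$.
Integrating over the value of a marked child shows that
\begin{equation}\label{port}
\nu^p\le c^C(1+g^2)^{-1}dg,
\end{equation}
and that $\nu^p$ is $c^{30}$-Lipschitz on $[1/(2c),2/c]$. As
$\|\nu^p-\nu^s\|\le3c^{-2000}$, it follows that $\nu^p\ge\sigma$. So the joint law
of value and status is invariant, and Kolmogorov's theorem gives a stationary
labelling of the Poisson tree.

The \emph{cluster} $\cC_v$ consists of $v$ and the clusters of its free children,
and $\cC=\cC_o$.

\begin{lemma}\label{path}
Let $\mathcal B$ be an event concerning a labelled subtree. The expected number of
$v\in\cC$ in generation $n$ whose subtree satisfies $\mathcal B$ is at most
$c^{C-n/4}\PP(\mathcal B)$. One gains a factor $\eps^{0.98}$ by also requiring a
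side potential outside $[c/200,2c]$ on the path from $v$ to $o$.
\end{lemma}

\begin{proof}
Go up from $v$. Given the past, $201$ consecutive ancestors are all free with
probability at most $2c^{-300}$. Indeed, outside an event of probability
$3c^{-2000}$, the last one is a port unless the previous one has $|Y|<1$, and
Lemma \ref{mix} applies. For the second claim, sum over the position of the
exceptional potential and ignore the block that contains it.
\end{proof}

In particular $\EE|\cC|\le c^C$. Let $H$ be the adjacency matrix of $\cC$ plus
the diagonal matrix whose entry at $v$ is the sum of $g_u$ over the port children
of $v$. Define rational functions
\[
Z_v(E)=E-\sum_{u\text{ port}}g_u-\sum_{u\text{ free}}1/Z_u(E).
\]
Then $Z_v(E_*)=Y_v$ and $1/Z_o(E)=(E-H)^{-1}_{oo}$. For each shape of the
cluster, the law of the port values is dominated by a multiple of a product of
measures \eqref{port}. In particular $Z_o(E)\notin\{0,\infty\}$ almost surely for
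each $E\in\cE$.

\begin{proof}[Proof of Theorem \ref{curve}]
Let $|c'-c|\le\eps^4$ and $\rho'=\rho_{c',E}$. Then $\rho'-F_{c,E}(\rho')$ is
$c'-c$ times an average of $\delta_{V-1/Y}-\delta_V$, where
$V,Y\in[c/300,3c]$ except with probability $C\eps^{0.98}$. By \eqref{resp} and
Lemma \ref{infl}(b), $|r(\rho')-r(\rho_{c,E})|\le Cc^{-3}|c'-c|$. So $\Lambda$ is
continuous and strictly increasing in $c$. By Lemma \ref{kernel} it equals $1$ at
a unique point $c_*(E)=E+O(1)$.

To see that $c_*$ is continuous, it suffices to show that
$r(\rho_{c,E'})\to r(\rho_{c,E_*})$ as $E'\to E_*$ in $\cE$. Let $\tilde\rho$ be
the law of the variable equal to $Y_o$ if $o$ is a port and to $Z_o(E')$
otherwise. Then
\[
\tilde\rho-F_{c,E'}(\tilde\rho)=\EE\big[\delta_{Y_o}-\delta_{Z_o(E')};\ o\text{ is a port}\big].
\]
The shift $Z_o(E')-Y_o$ does not depend on the value of a marked child.
Integrating over this value bounds the norm by
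$c^C\EE\min(1,|Z_o(E')-Y_o|)$, which tends to $0$. By Proposition \ref{fix}(iv)
and \eqref{bil}, $r(\tilde\rho)-r(\rho_{c,E'})\to0$. Also
$r(\tilde\rho)\to r(\rho_{c,E_*})$, by \eqref{bil} and the $L^2$ continuity of
translations applied to the fixed eigenfunction at $E_*$.

It remains to show that the sign of $\Lambda-1$ decides whether $\cY(E+i0)$ is
real. This is done in the appendix.
\end{proof}

\subsection{Widths and eigenvalues}

For a real rational function $f$ that is constant or preserves the upper
half-plane, define its \emph{width}
\[
{\rm w}(f)=\inf\{|E-E_*|:\ d(f(E),f(E_*))\ge1/10\}.
\]

\begin{lemma}\label{width}
(a) $f'/(1+f^2)\le C/{\rm w}(f)$ for $|E-E_*|\le{\rm w}(f)/2$.

(b) Let $f=E-\sum_{u=1}^N1/f_u$, with $g_u=1/f_u(E_*)$ finite. If
${\rm w}(f)\le t\le1/100$, then for some $u$,
\[
{\rm w}(f_u)\le tA_u,\qquad
A_u=CN\min\Big(1+g_u^2,\ \big(E_*+\textstyle\sum_{u'\ne u}|g_{u'}|\big)^2\Big).
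\]

(c) If moreover all ${\rm w}(f_u)$ exceed $R^2t$, with $R\ge10$, then the set of
$E$ with $|E-E_*|\le2Rt$ and $|f(E)|\le\sqrt R$ has measure at most $C\sqrt R\,t$.
\end{lemma}

\begin{proof}
(a) Rotate the circle so that $f(E_*)=0$. Then $|f|\le1$ within ${\rm w}(f)$ of
$E_*$. The partial fraction expansion shows that $f'$ varies by a factor at most
$9$ on the half interval.

(b) Suppose not. At most one index $u$ attains the minimum through the second
expression only. By (a), every other $1/f_u$ varies by at most $1/(100N)$ within
distance $t$ of $E_*$. The exceptional one varies by $O(t/{\rm w}(f_u))$ on the
circle, and it is translated by at most $E_*+\sum_{u'\ne u}|g_{u'}|+1$. So $f$
moves by less than $1/10$ if $C$ is large.

(c) We claim that $\im f(E_*+iRt)\ge\kappa R$. If $f$ has a pole within $2Rt$ of
$E_*$, then (a) shows that its residue is at least $\kappa R^2t$ in modulus,
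which gives the claim. Otherwise $f'\le C\im f(E_*+iRt)/(Rt)$ within distance $t$
of $E_*$, and the claim follows from ${\rm w}(f)\le t$. Now $f$ maps
${\rm Cau}(E_*+iRt)$ to a Cauchy law, which gives mass at most $C/\sqrt R$ to
$[-\sqrt R,\sqrt R]$.
\end{proof}

From now on $|c-\lambda|\le C$. For a finite rooted unlabelled tree $S$, let
\[
p(S)=\lambda^{|S|-1}e^{-\lambda|S|}/|{\rm Aut}\,S|
\]
be its probability under the Poisson$(\lambda)$ law. Changing $\lambda$ to $c$
changes this probability by a factor $e^{O(|S|)}$, and moving the root changes it
by a factor at most $|S|$. There are $O(2.96^n)$ such trees with $n$ vertices
\cite{Ot}.

We need a version for intervals of the Parter--Wiener argument \cite{Pa}:
\begin{equation}\label{split}
\begin{minipage}{0.85\textwidth}
a forest with two eigenvalues in an interval $J$, counted with multiplicity,
contains two disjoint subtrees that each have an eigenvalue in $J$.
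\end{minipage}
\end{equation}
Indeed, root the forest and take a lowest vertex $v$ whose subtree has an
eigenvalue in $J$. By interlacing, some component of the forest minus $v$ has one
too, and it does not lie below $v$.

Call a vertex of $\cC$ \emph{bare} if it has no port child, and let $H_0$ be the
adjacency matrix of the bare vertices. A Poisson family contains no port with
probability at most $e^{1-c}$. So the expected number of bare copies of $S$ in
$\cC$ with top $o$ is at most $e^{C_0|S|}p(S)/|S|$, for an absolute $C_0$. Let
$\cM(u)$ be the sum of $e^{C_0|S|}p(S)$ over the trees having an eigenvalue
within $u$ of $E_*$.

\begin{lemma}\label{wegner}
Let $\mu_v$ be the spectral measure of $H$ at $v$, let $J$ be an interval and
$u\le1/4$.

(a) $\EE\sum_{v\in\cC\text{ not bare}}\mu_v(J)\le c^C|J|^{1/6}$.

(b) $\PP(|g_o|\ge u^{-24})\le c^C(u+\cM(u))$.

(c) $H_0$ has two eigenvalues within $u$ of $E_*$ with probability at most
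$c^C\cM(u)^2$.
\end{lemma}

\begin{proof}
(a) Sum over $v$ in generation $n$ and over its port children, and fix everything
except the value $g$ of this child. On the event $v\in\cC$, the cluster consists
of the path from $o$ to $v$ and the clusters of the free children adjacent to it.
It does not depend on $g$, which is simply added to $H_{vv}$. Spectral averaging
\cite{SW} states that $\int\mu_v(J)\,dg=|J|$. With \eqref{port}, generation $n$
contributes at most $c^{C+n}|J|$. It also contributes at most $c^{C-n/4}$. Take
the geometric mean with weights $1/6$ and $5/6$.

(b) By Lemma \ref{path}, outside an event of the stated probability,
$|\cC|\le1/u$ and $H_0$ has no eigenvalue within $u$ of $E_*$. If
$|g_o|\ge u^{-24}$, then $H$ has a unit eigenvector with eigenvalue within
$u^{24}$ of $E_*$. The eigenvalue equation on the bare vertices shows that its
squared norm on the other vertices is at least $u^3/5$. Apply (a).

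(c) Use \eqref{split}. Either the two subtrees lie in the clusters of two
different children of one vertex, or one lies in the cluster of an extra child of
a vertex of the other. In both cases Mecke's formula and Lemma \ref{path} give
the bound.
\end{proof}

\section{A narrow resonance}

\subsection{Admissible energies}

Let $g_\star(E)=E/(E^2-k)$ be the resolvent at the centre of the star with $k$
leaves, and let $p_\star=e^{-\Gamma}$ be the value of $p$ on this star. Thus
$\Gamma\sim\lambda k$.

We choose, in this order, a large absolute constant $B$, the integer $\lambda$, a
large number $R$, a small $\delta>0$ and, later, a large integer $\ell$. From
here on, $o(1)$ denotes a quantity that can be made arbitrarily small, for fixed
$\lambda$, by the choice of $R$ and $\delta$, uniformly in all later choices. Put
\[
D=2\log\frac1\delta,\quad D'=D+\sqrt D,\quad
\alpha=\frac{\Gamma+Bk}D,\quad\alpha_-=\frac{\Gamma-Bk}D,\quad
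\beta=\frac D{1000k}.
\]
For every finite tree $S$ and every eigenvalue $\theta\ne\lambda$ of $S$, call
$[\theta-e^{-\beta|S|},\theta+e^{-\beta|S|}]$ a \emph{bad interval of order}
$|S|$. Remove all bad intervals from $(\lambda+\delta,\lambda+2\delta)$, and let
$\cA$ consist of the remaining points that are transcendental and are density
points of the remaining set. The bad intervals of order at most $10^4k$ miss
$(\lambda+\delta,\lambda+2\delta)$ for small $\delta$, and the others have total
length less than $\delta^2$. So $\cA\ne\emptyset$.

\begin{lemma}\label{tails}
For $E_*\in\cA$ and $g\sim\nu$, with $C$ independent of $B$,
\[
\PP(|g|>C_\lambda)\le e^{Ck}p_\star,\qquad
\EE\big[|g|^{10\alpha};\,|g|>2/\delta\big]=o(1).
\]
\end{lemma}

\begin{proof}
Take $u=e^{-\lambda^4}$ in Lemma \ref{wegner}(b). A tree with spectral radius at
least $\lambda-u$ has $n=k+j$ vertices, with $j\ge1$. The trace of the fourth
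power of its adjacency matrix gives
$k^2\le\sum_v\deg(v)^2\le(\max\deg+2)n$, so $\max\deg\ge k-j-2$. Counting plane
trees, the sum of $p$ over these trees is at most
$(4\lambda e^{-\lambda})^nk^{j+3}/k!$. Summing over $j$ gives
$\cM(u)\le e^{Ck}p_\star$.

If $u<\delta$, the trees counted in $\cM(u)$ satisfy $e^{-\beta|S|}\le u$. So
$\cM(u)\le u^{\lambda/(2\beta)}\le u^{400\alpha}$, and Lemma \ref{wegner}(b)
gives $\EE|g|^{12\alpha}\le C_\lambda$. It remains to see that
$\PP(|g|>2/\delta)=o(1)$. On this event $H$ has an eigenvalue in
$(\lambda,\lambda+3\delta]$. For a fixed shape and fixed port values, this fails
for small $\delta$. We conclude by dominated convergence, using \eqref{port} and
the fact that the cluster with its ports has expected size at most $c^C$.
\end{proof}

Let $\Sigma=C(N+1)(E_*+\sum_{i\le N}|g_i|)^2$ for a Poisson family, with $C$ as in
Lemma \ref{width}(b). It dominates $(1+|V|)^2$ for $V=E_*-\sum g_i$. Lemma
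\ref{tails} gives a number $R_1$, depending only on $\lambda$, such that
\begin{equation}\label{sigma}
\PP(\Sigma>R_1)\le e^{Ck}p_\star,\quad
\PP\big(2C(N+1)>R_1\big)\le\eps p_\star,\quad
\EE\big[\Sigma^\alpha;\Sigma>e^{D'}\big]=o(1).
\end{equation}

\subsection{Choice of the energy}

Put
\[
\tau=\lambda^{-3\ell},\quad q=e^{-1.009\lambda\ell},\quad x_0=k\ell,\quad
L=\Big\lfloor\frac{\ell}{10^4k}\Big\rfloor,\quad X=L(D-4),
\]
and note that $x_0/X=o(1)$. A quantity is \emph{negligible} if it is
$O(e^{-2.01\lambda\ell})$ as $\ell\to\infty$. Define
\[
m(x)=\PP\big({\rm w}(Z_o)\le e^{-x}\big).
\]

\begin{proposition}\label{energy}
Let $J$ be an open interval meeting $\cA$. For large $\ell$ there are
$E_*\in\cA$ and $p_0\in[e^{-2.006\lambda\ell},e^{-1.0095\lambda\ell}]$ such that,
for all $|c-\lambda|\le C$:
\begin{enumerate}
\item[(i)] the window $|E-E_*|\le\tau/4$ lies in $J$, its points outside $\cA$
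have measure at most $e^{-10X}$, and $\PP(|g|\ge e^{x_0})\le q$ at each of its
transcendental energies;
\item[(ii)] $m(X)\ge e^{-C\ell}p_0\,p_\star^L\ge e^{-2.007\lambda\ell}$;
\item[(iii)] $m(x_0)\le e^{C\ell}p_0$.
\end{enumerate}
The constants do not depend on $B$.
\end{proposition}

\begin{proof}
We may assume $J\subset(\lambda+\delta,\lambda+2\delta)$. For a finite rooted
tree $S$, let $g_S$ be its resolvent at the root and $f_S=1/g_S$. A function
\emph{sweeps} an interval if it increases continuously through it.

A \emph{star step} joins $S$ and a star with $k$ leaves to a new root, so that
$f_S$ becomes $E-g_\star-1/f_S$. On $J$ we have $g_\star\ge1/(4\delta)$.
Therefore, if $f_S$ sweeps $[-1,1]$ on an interval, the new function does so on a
subinterval, where its derivative is at least $e^Df_S'/25$.

\emph{An energy far from all small trees.} Let $n_2$ be a large integer, fixed
before $\ell$. As $\cA\cap J$ has positive measure, $J$ contains an interval of
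length $n_2^{-1/4}$ that avoids the bad intervals of order at most
$\frac1{10}\log n_2$. Attach $n_1$ leaves and $n_2$ stars with $4k$ leaves to a
root. This gives
\[
f_0=E-n_1/E-n_2E/(E^2-4k).
\]
For a suitable $n_1$, this function sweeps $[-1,1]$ in the middle third of that
interval, with $f_0'\le C_\lambda n_2$. For $d_1,\dots,d_\ell\in\{0,1,2\}$, add
successively new roots carrying $d_j$ leaves, so that $f_j=E-d_j/E-1/f_{j-1}$.
The intervals on which $f_j$ sweeps $[0.9/\lambda,1.1/\lambda]$ form a nested
ternary family. Since $f_j'\le2kf_{j-1}'$ there, distinct intervals of level $j$
are at least $(2k)^{-j}/(C_\lambda n_2)$ apart.

A bad interval of order $n>\frac1{10}\log n_2$, enlarged by $\tau$, thus meets at
most one interval of level $\min(2n,\ell)$. As $2.96^{1.01}<3$,
\[
\sum_{\frac1{10}\log n_2<n\le1.01\ell}Cn\,2.96^n\,(9^{-n}+3^{-\ell})<\frac12 .
\]
At least half of the sequences satisfy $\sum d_j\le\ell$. For one of them, the
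interval of level $\ell$ is at distance more than $\tau$ from all bad intervals
of order at most $1.01\ell$. Add one more root, so that the new function sweeps
$[-1,1]$ there, and make $\lceil40\ell\log\lambda/D\rceil$ star steps. We obtain
a tree $S_0$ with $|S_0|\le2.005\ell$ and $p(S_0)\ge e^{-2.006\lambda\ell}$, whose
resolvent has a pole $\theta_0$ of residue at most $\tau^{12}$. No tree with at
most $1.01\ell$ vertices has an eigenvalue within $\tau$ of $\theta_0$. By
\eqref{split}, $S_0$ has no other eigenvalue there.

Statement (i) now holds for any $E_*$ within $\tau/10$ of $\theta_0$. Indeed, the
bad intervals of higher order have total length at most
$e^{-\beta\ell}\le e^{-10X}$. Also $\cM(\tau/2)\le e^{-1.0095\lambda\ell}$
throughout the window, so Lemma \ref{wegner}(b) gives the tail bound.

\emph{A cheapest core.} Call $(S,\theta)$ a \emph{core} if $\theta$ is a pole of
$g_S$ with residue at most $\tau^{12}$ and there is no other pole within $\tau^2$
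of it. Choose a core maximising
\[
\log p(S)-k\ell\,|\theta-\theta_0|/\tau,
\]
and put $p_0=p(S)$. Comparison with $(S_0,\theta_0)$ gives $p_0\ge p(S_0)$ and
$|\theta-\theta_0|\le3\tau/\lambda$. Hence $1.01\ell<|S|\le3\ell$, and $p_0$ is
in the stated range.

On $|E-\theta|\le\tau^6$, the regular part of $g_S$ varies by $O(\tau^2)$, while
the polar part takes all values of modulus at least $1$. So one of the functions
$E-g_S$ and $E-g_\star-g_S$ sweeps $[-1,1]$ there, with derivative at least $1$.
After $L$ more star steps, the sweep occurs on an interval of length at most
$e^{-X}/2$. Choose $E_*\in\cA$ within $e^{-X}/2$ of that interval. A finite tree
has no port, so it equals its cluster. This proves (ii).

\emph{Proof of (iii).} By \eqref{port} and Lemmas \ref{path} and \ref{wegner}(c),
outside an event of negligible probability, $|\cC|$ and all $|H_{vv}|$ are at most
$e^{10\lambda\ell}$, and $H_0$ has at most one eigenvalue within $\tau/2$ of
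$E_*$. If it has one within $\tau^2$, call it $\theta'$ and let $\varphi$ be its
unit eigenvector. Otherwise put $\varphi=0$. If $0<\varphi(x)^2\le\tau^{12}$, then
the bare component of $x$, rooted at $x$, forms a core with $\theta'$. By
maximality its value of $p$ is at most $2p_0$. There are $e^{O(\ell)}$ trees with
at most $3\ell$ vertices, and larger bare components have negligible probability.
So, outside an event of probability $e^{C\ell}p_0$, all non-zero entries of
$\varphi$ exceed $\tau^6$ in modulus.

Let $\chi$ be a unit eigenvector of $H$ with eigenvalue within $\tau^2/2$ of
$E_*$, orthogonal to $\varphi$ in case $\varphi$ is itself an eigenvector of $H$.
Let $\chi_1$ be its restriction to the vertices that are not bare. The equation on
the bare vertices gives $\chi=a\varphi+O(|\cC|\tau^{-2}\|\chi_1\|)$, where
$a=\langle\chi,\varphi\rangle$. If $a\ne0$, then $\varphi$ is not an eigenvector
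of $H$. So some non-bare vertex is adjacent to its support, and at exactly one
vertex since $\cC$ is a tree. The equation at that non-bare vertex gives
$|a|\tau^6\le Ce^{20\lambda\ell}\tau^{-2}\|\chi_1\|$. In all cases
$\|\chi_1\|\ge e^{-21\lambda\ell}$.

By Lemma \ref{wegner}(a), with all but negligible probability no such $\chi$ has
its eigenvalue within $s_1=e^{-300\lambda\ell}$ of $E_*$. Then
$1/Z_o=\omega/(E-\theta')+g_1$, where $\omega=0$ or $\omega>\tau^{12}$, and
$|g_1|\le2/s_1$, $|g_1'|\le4/s_1^2$ for $|E-E_*|\le s_1/2$. According as the polar
part exceeds $4/s_1$ or not, we find $Z_o'/(1+Z_o^2)\le C\tau^{-12}s_1^{-2}$
there. Hence ${\rm w}(Z_o)>e^{-x_0}$.
\end{proof}

\subsection{Choice of the scale}

Call $v$ \emph{$x$-minimal} if ${\rm w}(Z_v)\le e^{-x}$ and all other vertices
$u\in\cC_v$ have ${\rm w}(Z_u)>e^{-x}$. Put
\[
\Delta(x)=\PP\big(o\text{ is $x$-minimal},\ |Y_o|\le1\big)\le m(x).
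\]
This is the probability that the root is reopened at $E_*$ by a resonance
narrower than $e^{-x}$. We look for a scale where $m$ is nearly constant and
$\Delta$ is not much smaller than $m$.

\begin{proposition}\label{scale}
There is $x_*\in[X/4,X]$ such that $\Delta=\Delta(x_*)$ satisfies
\begin{gather}
m(x_*-2\log R)-m(x_*)=o(1)\Delta,\label{F1}\\
m(x_*-y)\le e^{Ck+\alpha y}\Delta\qquad(0\le y\le x_*-x_0),\label{F2}\\
\Delta\ge\max\big(e^{-C\ell}p_0e^{-\alpha x_*},\ e^{-2.007\lambda\ell}\big).\label{F3}
\end{gather}
\end{proposition}

\begin{proof}
Let $\gamma\in\{\alpha_-,\alpha\}$ and let $x$ maximise $m(y)e^{\gamma y}$ on
$[x_0,X]$. We claim that if $x\ge7x_0$, then for all $x'\le x-D'$,
\begin{equation}\label{step}
m(x)\le e^{C_1k}p_\star\big(\Delta(x')+\eps^{0.98}m(x')\big),
\end{equation}
with $C_1$ independent of $B$. By Lemma \ref{path},
$m(x)\le c^C\PP(o\text{ is $x$-minimal})$. If $o$ is $x$-minimal, Lemma
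\ref{width}(b) gives a free child $u$ with $e^{-x}<{\rm w}(Z_u)\le e^{-x}A_u$.
Here $A_u$ is at most the variable $\Sigma$ of the other children, which is
independent of the subtree of $u$. There are four cases.
\begin{itemize}
\item $A_u\le R_1$. The probability is at most
$c(m(x-\log R_1)-m(x))=o(1)m(x)$.
\item $A_u>e^{6x_0}$. Then $o$ has at least $e^{x_0}$ children, or two children
with $|g|\ge e^{x_0}$. The probability is at most $2c^2q^2$, which is negligible.
\item $e^{D'}<A_u\le e^{6x_0}$. By maximality and \eqref{sigma}, the probability
is at most $c\,m(x)\EE[\Sigma^\alpha;\Sigma>e^{D'}]=o(1)m(x)$.
\item $R_1<A_u\le e^{D'}$. By \eqref{sigma}, the part $|g_u|\le1$ has probability
at most $c\eps p_\star m(x')$, and the remaining part at most
$e^{Ck}p_\star\PP(|Y_o|<1,\ {\rm w}(Z_o)\le e^{-x'})$.
\end{itemize}
On the last event, $\cC$ contains an $x'$-minimal vertex $v$. If $|Y_v|>1$ and all
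side potentials above $v$ lie in $[c/200,2c]$, then $|Y_o|>1$. So Lemma
\ref{path} bounds the probability of this event by
$c^C(\Delta(x')+\eps^{0.98}m(x'))$. This proves \eqref{step}.

Take first $\gamma=\alpha_-$. If $x\ge7x_0$, then
$m(x-D')\le e^{\Gamma-Bk+1}m(x)$, which contradicts \eqref{step} for $B>C_1+1$.
So $x<7x_0$, and Proposition \ref{energy}(iii) gives
$m(y)\le e^{C\ell}p_0e^{-\alpha_-y}$ on $[x_0,X]$.

Take now $\gamma=\alpha$. By Proposition \ref{energy}(ii),
\[
e^{-C\ell}p_0e^{BkL}\le m(X)e^{\alpha X}\le m(x)e^{\alpha x}
\le e^{C\ell}p_0e^{2Bkx/D}.
\]
For large $B$ this forces $x\ge X/3$. On $[x-D'-2\sqrt D,\,x-D']$ the monotone
function $m$ is at most $C_\lambda m(x)$. So there is
$x_*\in[x-D'-\sqrt D,\,x-D']$ with $m(x_*-2\log R)-m(x_*)=o(1)m(x)$. By
maximality, $m(x_*-y)\le e^{\Gamma+Bk+1+\alpha y}m(x)$. The last term of
\eqref{step} at $x'=x_*$ can therefore be absorbed, and
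$e^\Gamma m(x)\le2e^{C_1k}\Delta$. The three statements follow.
\end{proof}

\section{Oscillations of the critical curve}

We now prove Theorem \ref{osc}. Let $E_*$ be given by Proposition \ref{energy},
take $c=c_*(E_*)$, and let $x_*,\Delta$ be given by Proposition \ref{scale}. Put
\[
t=e^{-x_*},\qquad s=R^2t,\qquad {\rm w}={\rm w}(Z_o).
\]
Let $\mathcal G$ be the event that ${\rm w}\le t$ and that all other vertices of
$\cC$ have width larger than $s$. By Lemma \ref{width}(c), Markov's inequality,
\eqref{F2} and Proposition \ref{energy}(i), there is on each side of $E_*$ an
energy $E'\in\cA\cap J$ with $Rt\le|E'-E_*|\le2Rt$ and
\begin{equation}\label{blocked}
\PP\big(\mathcal G,\ |Z_o(E')|\le\sqrt R\big)=o(1)\Delta .
\end{equation}
Write $\rho_*=\rho_{c,E_*}$ and $\rho'=\rho_{c,E'}$. It suffices to show that
$r(\rho')<r(\rho_*)$, for then $\Lambda(c,E')<1$ and $c_*(E')>c$.

We go through an intermediate law, in which the energy moves but the narrow
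resonances do not. Call $v$ \emph{frozen} if it is a port or if $\cC_v$ contains a
vertex of width at most $s$. Put $\tilde Y_v=Y_v$ if $v$ is frozen and
$\tilde Y_v=Z_v(E')$ otherwise, and let $\tilde\rho$ be the law of $\tilde Y_o$.
The theorem follows from the next two lemmas.

\begin{lemma}\label{gain}
$\|\tilde\rho-\rho'\|\le q$ and $r(\tilde\rho)-r(\rho')\ge\kappa\Delta$.
\end{lemma}

\begin{proof}
Let $Y^+=E'-\sum_u1/\tilde Y_u$, the sum being over the children of $o$. It
equals $\tilde Y_o$ unless $o$ is frozen, so
\begin{equation}\label{defect}
\tilde\rho-F_{c,E'}(\tilde\rho)=\EE\big[\delta_{Y_o}-\delta_{Y^+};\ o\text{ is frozen}\big].
\end{equation}
When $o$ is a port, we integrate over the value of a marked child and use Lemma
\ref{width}(a). By \eqref{F2}, this part of \eqref{defect} has norm at most
\[
c^C\big(Rt+\EE[Rt/{\rm w};\ {\rm w}>s]\big)=o(1)\Delta,
\]
the contribution of ${\rm w}>e^{-x_0}$ being negligible. The root is free and
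frozen with probability at most $e^{Ck}\Delta$, by Lemma \ref{path} and
\eqref{F2}. Since $\|\tilde\rho-\rho_*\|\le4c^{-2000}$, Proposition
\ref{fix}(iv) applies and gives $\|\tilde\rho-\rho'\|\le e^{Ck}m(x_0)\le q$. By
\eqref{resp}, we have to integrate $\psi$ against \eqref{defect}. Ports contribute
$o(1)\Delta$. For a free root there are two cases.

Suppose that some free child $u$ is frozen. If there are at most $c^3$ other
children, all with $|g|\le1$, then $|Y^+-Y_o|\le Cc^3/R$ and Lemma \ref{infl}(c)
applies. This fails with probability at most $c^C\eps^{0.98}$, independently of
$u$. So this case contributes at most $e^{Ck}\eps^{1/3}\Delta$ in modulus.

Otherwise $Y^+=Z_o(E')$ and ${\rm w}\le s$. By \eqref{F1} we may assume
${\rm w}\le t$, which is the event $\mathcal G$; on $\mathcal G$ the root is
indeed free, by Lemma \ref{width}(b). By \eqref{F1} and Lemma \ref{path},
$\PP(\mathcal G,|Y_o|\le1)=(1-o(1))\Delta$. Lemma \ref{infl}(a) for $Y_o$, and
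Lemma \ref{infl}(b) with \eqref{blocked} for $Y^+$, give
\[
\EE[\psi(Y_o)-\psi(Y^+);\mathcal G]\ge\big(\kappa-e^{Ck}\eps^{1/3}-o(1)\big)\Delta .
\qedhere
\]
\end{proof}

The remaining comparison concerns resonances of the transfer matrices themselves.
These must be insulated at both ends, which makes them rarer.

\begin{lemma}\label{loss}
$|r(\tilde\rho)-r(\rho_*)|\le\eps^{1/4}\Delta$.
\end{lemma}

\begin{proof}
Put $V=Y_o$ and $V'=\tilde Y_o$. They are equal if $o$ is frozen. Otherwise
${\rm w}>s$ and $d(V,V')\le CRt/{\rm w}$. Consider the events
\[
\cN=\{o\text{ is not frozen},\ {\rm w}\le e^{-x_0}\},\qquad
\cH=\{|V|>e^{3x_0}\},
\]
both of probability at most $2cq$. Let $V''=V$ on $\cN$ and $V''=V'$ elsewhere, so
that $d(V,V'')\le CRte^{x_0}$. Let $\rho_0$ and $\rho_1$ be the laws of $V$ and
$V''$ restricted to $\cH^c$, and let $\rho_2$ be the law of $V''$. We apply
\eqref{bil} to the consecutive terms of
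\[
\rho_*,\quad\rho_0,\quad\rho_1,\quad\rho_2,\quad\tilde\rho .
\]
The first two are within $c^Cq$ of $\rho_*$, and the last three are within $c^Cq$
of $\rho'$.

If $N_n$ is the size of generation $n$, all moments of $N_n/c^n$ are bounded in
$n$. So for every event $\mathcal B$,
\begin{equation}\label{bias}
\EE[N_nc^{-n};\mathcal B]\le C_\lambda\PP(\mathcal B)^{1-10^{-6}}.
\end{equation}

\emph{Huge letters: the pairs $(\rho_*,\rho_0)$ and $(\rho_1,\rho_2)$.} Let $\QQ$
and $g$ refer to a fixed point $\rho\in\{\rho_*,\rho'\}$. We claim that for all
$y>0$,
\begin{equation}\label{align}
\QQ(|\zeta|\ge y)\le C_\lambda\PP(|g|\ge y/10)^{0.999}.
\end{equation}
If $|M_wi|\le1/y$, then $M_w$ maps a subset of $[-2,2]$ of measure at least $1$
into $[-10/y,10/y]$. By Proposition \ref{fix}(iii), for $n$ independent letters
of law $\rho$ this has probability at most
\[
C_\lambda(P_\rho^n\rho)([-10/y,10/y])=C_\lambda\EE[N_nc^{-n};\,|g_o|\ge y/10].
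\]
On words of length $n$, $\QQ$ is at most $(2c)^{n+2}\rho^{\otimes n}$ and has mass
at most $c^Ce^{-\kappa cn}$. Interpolating and using \eqref{bias} gives
\eqref{align}.

Take $y=e^{2x_0}$. By \eqref{theta} and Proposition \ref{energy}(i),
$\phi\le C_\lambda q^{0.999}$ outside $[-e^{3x_0}/2,e^{3x_0}/2]$. So these two
steps change $r$ by at most $C_\lambda q^{1.999}$, which is negligible.

\emph{Narrow letters: the pair $(\rho_2,\tilde\rho)$.} Up to a negligible error
$C_\lambda q^2$, we may use the measure $\QQ$ of $\rho'$ for both eigenfunctions.
By \eqref{F2},
\[
\EE\big[\min(1,\mathcal KRt/{\rm w})^{1/8};\cN\big]
\le e^{Ck}\Delta\big(R^{-1/20}+\mathcal K^\alpha\one_{\mathcal K>\sqrt R}\big).
\]
In view of \eqref{holder} and Lemma \ref{kernel}, this step changes $r$ by at most
$\eps^{1/3}\Delta$, provided that
\begin{equation}\label{moment}
\iint\mathcal K^\alpha\one_{\mathcal K>\sqrt R}\;d\QQ\,d\QQ\le e^{Ck}\eps^{0.98}+o(1).
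\end{equation}

To prove \eqref{moment}, bound $\|M_w\|^{2\gamma}$ by giving each letter the
weight $(1+|V|)^{2\gamma}$, where $\gamma\le\alpha_-$. Call a letter large if
$(1+|V|)^2>R_1$. The other letters have weight $1+o(1)$. By \eqref{sigma}, which
holds at $E'$ as well as at $E_*$, the large letters have total weighted mass at
most $e^{Ck}p_\star e^{\gamma D'}+o(1)$. This is at most $e^{-k}$ if $B$ is large,
and at most $\eps$ if $\gamma\le3\alpha/4$. In particular the weighted $\QQ$-mass
of the words of length $n$ is still at most $c^Ce^{-\kappa cn}$.

By symmetry assume $|\zeta|\ge|\zeta'|$, and put $u=1+|\zeta|^2$. Then
$\mathcal K\le C\min(\|M_w\|^2,u\|M_{w'}\|^2)$, so $\|M_w\|\ge\kappa R^{1/4}$ on
the domain of integration. We split this domain in three.
\begin{itemize}
\item $u\le\|M_w\|$. Then $\mathcal K\le C\|M_w\|^{3/2}\|M_{w'}\|$, and $w$ has a
large letter or has length at least $(\log R)/C_\lambda$. This contributes at most
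$c^C\eps+o(1)$.
\item $u>\max(\|M_w\|,e^{D'})$. Then $\mathcal K\le Cu^2$. By \eqref{align} and
Lemma \ref{tails}, $\QQ(u\ge e^y)\le o(1)e^{-4\alpha y}$ for $y\ge D'$. This
contributes $o(1)$.
\item $\|M_w\|<u\le e^{D'}$. Then
$\mathcal K^\alpha\le e^{Ck}\|M_w\|^{2\alpha_-}$. Some letter of $w$ lies in
$(-2,2)$, since otherwise $|M_wi|\ge1$ and $u\le2$. This contributes at most
$e^{Ck}\eps^{0.98}$.
\end{itemize}

\emph{The other letters: the pair $(\rho_0,\rho_1)$.} Use the minorant $\rho^s$ of
$\rho_*$ in both expansions \eqref{exp}, so that all letter measures are dominated
by $2\rho_0+\rho_1$. Words longer than $C\ell$ contribute a negligible amount. At
the cost of a factor $c^{C\ell}$, we may therefore fix the lengths and treat the
letters of $wV\bar w'$ as independent. Each has modulus at most $2e^{3x_0}$ and is
within $te^{8x_0}$ of a variable of law $\rho_*$.

Values $|\Theta(V)-\Theta(V'')|\le e^{-x_0/4}$ contribute a negligible amount.
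Otherwise \eqref{theta} shows that, for one of the two choices of the middle
letter, the partial products $P_j$ along the whole word have norms $n_j$
satisfying
\[
n_0=1,\qquad n_b:=\max_jn_j\ge e^{x_*/2-5x_0},\qquad n_{\rm last}\le e^{x_0}.
\]
Let $a<b<a'$ be the indices closest to $b$ at which $n_j\le n_be^{-100x_0}$. Every
letter has a matrix of norm at most $e^{4x_0}$, so $n_j\ge n_be^{-104x_0}$ for
$a\le j\le a'$. In particular, the part of the word up to $a$ and the part after
$a'$ both have squared norm at least $e^{x_*-Cx_0}$. By the weighted bound above
with $\gamma=\alpha_-$, each of these events has probability at most
$e^{C\ell-\alpha_-x_*}$ for fixed indices.

Consider the middle part. The most contracted directions of $P_j$ and $P_{j+1}$
make an angle at most $Ce^{4x_0}/(n_jn_{j+1})$. Also
$\|P_jP_i^{-1}\|\le n_in_j\vartheta+n_i/n_j+n_j/n_i$, where $\vartheta$ is the
angle between the most contracted directions of $P_i$ and $P_j$. Summing the
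angles gives
\[
\|P_{a'}P_a^{-1}\|\le e^{14x_0},\qquad
\|P_jP_i^{-1}\|\le e^{214x_0}\quad(a\le i\le j\le a'),
\]
whereas $\|P_bP_a^{-1}\|\ge e^{100x_0}$. As $x_0=o(1)x_*$, replacing the middle
letters by the nearby variables of law $\rho_*$ changes these products by less
than $1$. So the middle part yields a word of $n=a'-a$ independent letters of law
$\rho_*$, with norm at most $e^{15x_0}$ and with a prefix of norm at least
$e^{99x_0}$. Let $p_1$ be the probability of this event.

To bound $p_1$, view these letters as the side potentials above a vertex $v$ of
generation $n$. With conditional probability at least $\frac12c^{-2000n}$, the
coins of its ancestors all fail, $v$ is a port, and the vector $v_0=(Y_v,1)$ makes
an angle at least $e^{-x_0}$ with the most contracted direction of the prefix. Let
$v_j=(\xi_{j+1},\xi_j)$ be the successive images of $v_0$. The side potentials, as
functions of $E$, have derivative at least $1$. Differentiating \eqref{chain}
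therefore gives, at $E_*$,
\[
\frac{Z_o'}{1+Z_o^2}\ge\frac{\xi_1^2+\dots+\xi_n^2}{\|v_n\|^2}\ge e^{100x_0}.
\]
By Lemma \ref{width}(a), ${\rm w}\le e^{-x_0}$. Summing over $v$ and using
\eqref{bias}, we get $p_1\le c^{C\ell}m(x_0)^{1-10^{-6}}$.

The three parts of the word are independent for fixed indices. By Proposition
\ref{energy}(iii) and \eqref{F3}, and apart from negligible terms, this step
changes $r$ by at most
\[
c^{C\ell}\,p_0^{1-10^{-6}}e^{-2\alpha_-x_*}
\le\Delta\exp\big(C\ell\log\lambda+3\cdot10^{-6}\lambda\ell-\alpha x_*/2\big).
\]
Since $\alpha x_*\ge\alpha X/4\ge2\cdot10^{-5}\lambda\ell$, the last factor tends
to $0$ as $\ell\to\infty$.
\end{proof}

\section{Appendix: the criterion for absolutely continuous spectrum}

We complete the proof of Theorem \ref{curve}. Fix $E\in\cE$ such that
$\zeta=\cY(E+i0)$ is almost surely finite and non-zero and Proposition
\ref{fix}(v) holds. Let $\rho=\rho_{c,E}$, $T=T_\rho$ and $r=r(\rho)$, and let
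$M_n$ be a product of $n$ independent matrices $M_V$ with $V\sim\rho$. Put
$\iota(z)=\im z/(1+|z|^2)$.

\bigskip

\noindent\emph{The case $\Lambda<1$.} Under ${\rm Cau}(z)$, the variance of
$(y-i)/(y+i)$ is comparable to $\iota(z)$, and
$\iota(z)\le C\langle e_z,e_i\rangle$ by \eqref{xi}. Given the tree, put
independent variables of laws ${\rm Cau}(\zeta_v)$ at generation $n$ and run the
real recursion. The root gets the law ${\rm Cau}(\zeta)$. Apply the Efron--Stein
inequality conditionally on the tree. By Proposition \ref{fix}(v), the side
potentials have law $\rho$, so
\[
\EE\,\iota(\zeta)\le Cc^n\,\EE\,\iota(M_n\zeta)
\le Cc^n\,\EE\big[\langle T^ne_\zeta,e_i\rangle;\ \im\zeta>0\big]\le Cc^n\|T^n\|,
\]
with $M_n$ independent of $\zeta$. The right side tends to $0$, so $\zeta$ is
real.

\bigskip

\noindent\emph{The case $\Lambda>1$.} We first find $n$ such that
\begin{equation}\label{amp}
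c^n\,\PP(\|M_nv\|<1/2)\ge10\quad\text{for all unit vectors }v\in\RR^2 .
\end{equation}
Insert \eqref{exp} twice in $\langle T^nh,Uh\rangle$. As $0\le Q\le T^2$ and
$f\le c^Ce_i$,
\[
r^n\langle h,Uh\rangle\le C_\lambda\sum_{i,j\le n}r^{-2i-2j}\,\EE\,\Xi(M_{n+2i+2j})
+C_\lambda e^{-\kappa cn}.
\]
With \eqref{xi} and $cr>1$, this shows that $c^n\EE\|M_n\|^{-1}$ is unbounded. A
uniform unit vector $v$ satisfies $\|Mv\|\le2$ with probability at least
$\kappa/\|M\|$.

Next, the map $(V_1,\dots,V_6)\mapsto M_{V_6}\cdots M_{V_1}$ sends $(1,\dots,1)$
to the identity. It is a submersion there, since its partial derivatives give
three distinct nilpotent directions. By Proposition \ref{fix}(iii), the law of
this product dominates a multiple of Haar measure near the identity. As
$SL_2(\RR)$ is connected, the law of some longer product does so on
$\{\|M\|\le10\}$. With a fixed positive probability, this product therefore sends
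any given unit vector to a vector of norm less than $1/4$ and uniform direction.
This proves \eqref{amp}.

Suppose now that $\zeta$ is almost surely real, and let $z=E+i\eta$. Then
$\iota_v=\iota(\cY_v(z))$ is positive and tends to $0$ with $\eta$. For $v$ in
generation $n$, the recursion gives $\iota_o\ge\iota_v/\|M\xi\|^2$, where $\xi$ is
the unit vector along $(\cY_v(z),1)$ and $M$ is the product of the complex
matrices along the path. As $\eta\to0$, $M$ converges to $M_n$ and $\xi$ to a real
vector.

Fix a small $p>0$. Using extra randomness if needed, choose $\theta>0$ and an
event of probability exactly $p$ lying between $\{\iota_o>\theta\}$ and
$\{\iota_o\ge\theta\}$. Let $N$ count the vertices of generation $n$ whose subtree
satisfies this event and for which $\|M\xi\|<1$. For small $\eta$, \eqref{amp}
gives $\EE N\ge9p$, while $\EE N(N-1)\le p^2\EE N_n^2$. Hence
\[
p\ge\PP(\iota_o>\theta)\ge\PP(N\ge1)\ge9p-p^2\,\EE N_n^2,
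\]
which is false for small $p$.

So $u=\PP(\im\zeta>0)$ is positive. By \eqref{rec}, $\im\zeta>0$ if and only if
the same holds at some child, so $1-u=e^{-cu}$. Thus $u$ is the survival
probability. As finite trees give real values, the proof is complete. \qed

\end{document}
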